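\documentclass[letterpaper,11pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{algorithm,algpseudocode}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\algrenewcommand{\algorithmicrequire}{\textbf{Input:}}
\newcommand{\E}{\mathbb E}
\newcommand{\pr}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\bc}{\beta_{\mathrm c}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\en}{\mathsf e}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\clip}{clip}
\newcommand{\step}[1]{\par\medskip\noindent\textbf{#1}\ }
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
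\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Counting and search in the glass phase]{Approximate Counting Is as Hard as Search Throughout the Glass Phase of Mixed $p$-Spin Models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The partition function $Z_N$ of a mixed Ising $p$-spin model with $p\ge3$ can be approximated in polynomial time at every inverse temperature below the static threshold $\bc$. We prove a converse at every fixed $\beta>\bc$. Suppose that an algorithm estimates $\log Z_N$ to a small constant additive error, with a small constant failure probability. With polynomial overhead, we use it to find near ground states among the configurations with a prescribed distribution of spin magnitudes. When all interaction orders are at least three, we prove that this search problem defeats every Lipschitz algorithm. Hence $\bc$ is the exact threshold for approximate counting, unless polynomial-time algorithms outperform Lipschitz algorithms on these landscapes. For pure Ising models with large $p$, and for pure spherical models with any $p\ge3$, the reduction finds near ground states of the original model at every $\beta>\bc$. The proof replaces self-reducibility by the fact that, with probability bounded below, the Gibbs measure condenses on one state. That state can be read off from the gradient of $\log Z_N$.
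\end{abstract}

\maketitle
\setcounter{tocdepth}{1}\tableofcontents

\section{Introduction and main results}

For the hard-core model on graphs of bounded degree, a phase transition marks the exact point at which approximate counting becomes intractable~\cite{Wei06,Sly10}. One would like the same statement for a typical instance of a mean-field spin glass. The algorithmic half is now available. Bencs, Huang, Lee, Liu and Regts~\cite{BHL25} gave quasi-polynomial algorithms below the second-moment threshold. Harbuzova, Lepsveridze, Majid and Moitra~\cite{HLMM26} and Wu~\cite{Wu26} obtained polynomial running time. Schmidhuber and Zlokapa~\cite{SZ26} reached the static threshold $\bc$ for Ising mixtures whose orders are all at least three. In the other direction, the lower bound of Gamarnik and K{\i}z{\i}lda\u{g}~\cite{GK21} concerns exact evaluation and does not detect the transition.

The classical way to show that counting is at least as hard as search is to fix the spins one at a time~\cite{JVV86}. As noted in~\cite{BHL25,Wu26}, this does not apply here. A conditioned instance is no longer typical, so an average-case algorithm may fail on it. We give a different reduction, all of whose queries are typical instances at one fixed temperature. It works at every $\beta>\bc$.

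\subsection{Definitions}

Fix a finite nonempty set $\cP\subseteq\{2,3,\ldots\}$ and coefficients $\gamma_p>0$, and put
\[
\xi(t)=\sum_{p\in\cP}\gamma_p^2t^p,\qquad p_m=\min\cP,\qquad P=\max\cP.
\]
By rescaling the temperature we assume $\xi(1)=1$. The model is \emph{pure} if $\cP=\{p\}$. We write $|\cdot|$ for the Euclidean norm of a vector or tensor. For $x,y\in\R^N$ we also write $R(x,y)=\langle x,y\rangle/N$ and $\|x\|=|x|/\sqrt N$.

Two models are treated together.
\begin{itemize}
\item In the \emph{Ising} model, $\Sigma_N=\{-1,1\}^N$, the group $\cG_N$ consists of the signed permutations, and $\mathcal I_p$ is the set of $p$-tuples of distinct sites.
\item In the \emph{spherical} model, $\Sigma_N=\{\sigma:\|\sigma\|=1\}$, the group $\cG_N$ is the orthogonal group, and $\mathcal I_p=[N]^p$.
\end{itemize}
The disorder $J$ is a standard Gaussian vector in $\R^d$, indexed by $\bigcup_p\mathcal I_p$. With $\rho_N$ the uniform probability measure on $\Sigma_N$, set
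\begin{align*}
H_N(x;J)&=\sum_{p\in\cP}\frac{\gamma_p}{N^{(p-1)/2}}\sum_{i\in\mathcal I_p}J_i\,x_{i_1}\cdots x_{i_p}\qquad(x\in\R^N),\\
F_N(\beta;J)&=\log\int e^{\beta H_N(\sigma;J)}\,\rho_N(d\sigma).
\end{align*}
After the entries of $J$ are symmetrized, the Ising model is the Gaussian zero-field model of~\cite{Wu26} with $a_p=\gamma_p\sqrt{p!}$, and its partition function satisfies $\log Z_N=F_N+N\log2$.

The limit $f(\beta)=\lim N^{-1}\E F_N(\beta;J)$ exists and is differentiable; see Lemma~\ref{lem:thermo}. Define
\[
\bc=\sup\{\beta\ge0:f(\beta)=\beta^2/2\},\qquad Q(\beta)=1-f'(\beta)/\beta.
\]
The number $Q(\beta)$ is the limiting mean of $\xi(R(\sigma^1,\sigma^2))$ for two Gibbs samples. It is positive for $\beta>\bc$.

\subsection{Counting and search problems}

An \emph{$\eps$-estimator at $\beta$} is a possibly randomized algorithm $\cA$ such that, for all large $N$,
\[
\pr\bigl(|\cA(J)-F_N(\beta;J)|>\eps\bigr)\le\eps.
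\]
Its cost $T(N)$ is the largest number of operations it uses on an input of size $N$. As in~\cite{Wu26,HLMM26}, we count exact real operations. Drawing a standard Gaussian variable also has unit cost. The parameter $\eps$ will be a constant, so an estimator does much less than an approximation scheme.

A \emph{profile} is a probability measure $\pi$ on $[0,1]$ with finitely many atoms, whose locations and weights are rational. Let $x_N(\pi)\in[0,1]^N$ have the $i/N$ quantile of $\pi$ as its $i$th coordinate. Put
\[
\Sigma_N(\pi)=\cG_N\,x_N(\pi),\qquad q_\pi=\int t^2\,d\pi(t),\qquad H_N^*(\pi)=\max_{z\in\Sigma_N(\pi)}H_N(z;J).
\]
In the Ising model, $\Sigma_N(\pi)$ consists of the vectors whose absolute coordinates have the prescribed distribution. In the spherical model it is a sphere. The point mass at $1$ gives $\Sigma_N$ in both cases. We call $y\in\R^N$ an \emph{$\eta$-solution for $\pi$} if some $z\in\Sigma_N(\pi)$ satisfies
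\[
\|y-z\|\le\eta,\qquad H_N(z;J)\ge H_N^*(\pi)-\eta N.
\]

A \emph{Lipschitz algorithm} is a sequence of maps $A_N:\R^d\to\{y:\|y\|\le1\}$ with $|A_N(J)-A_N(J')|\le L|J-J'|$, where $L$ does not depend on $N$. The maps may depend on an independent random seed. This is the class studied by Huang and Sellke~\cite{HS25}. It models gradient methods, approximate message passing and Langevin dynamics run for bounded time, and it attains the best energies known to be reachable in polynomial time~\cite{AMS21,Sub21}.

\subsection{Main results}

The first theorem applies to every mixture, in both models.

\begin{theorem}[Counting implies search]\label{thm:search}
Let $\beta>\bc$ and $0<\eta<Q(\beta)/2$. There are constants $\eps,C>0$, a finite set $\Pi$ of profiles, and $\pi_N\in\Pi$ with $\xi(q_{\pi_N})\ge Q(\beta)-\eta$ for large $N$, such that the following holds. Given an $\eps$-estimator at $\beta$ of cost $T(N)$, Algorithm~\ref{alg:search} returns a point $z_\pi\in\Sigma_N(\pi)$ for each $\pi\in\Pi$, using at most
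\[
CN^{P+1}\bigl(T(N)+N^P\bigr)
\]
operations, and
\[
\pr\bigl(H_N(z_{\pi_N};J)\ge H_N^*(\pi_N)-\eta N\bigr)\longrightarrow1.
\]
\end{theorem}

In the absence of pair interactions, this search problem lies a fixed distance beyond the reach of Lipschitz algorithms.

\begin{theorem}[The search problem has a barrier]\label{thm:barrier}
Let $p_m\ge3$ and $\beta>\bc$. There is $\eta_0>0$, depending only on the model and $\beta$, with the following property. For every $\eta$, the profiles in Theorem~\ref{thm:search} can be chosen so that each Lipschitz algorithm returns an $\eta_0$-solution for $\pi_N$ with probability tending to zero.
\end{theorem}

For the most studied models the profile can be removed altogether.

\begin{theorem}[Ground states of the original model]\label{thm:ground}
For every $\alpha>0$ there are $p_0$ and $\beta_1$ with the following property. Suppose that one of these conditions holds:
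\begin{enumerate}[\upshape(i)]
\item the model is pure and spherical, $p\ge3$, and $\beta>\bc$;
\item the model is pure and Ising, $p\ge p_0$, and $\beta>\bc$;
\item the model is any Ising mixture, and $\beta\ge\beta_1$.
\end{enumerate}
Then there are $\eps,C>0$ such that an $\eps$-estimator at $\beta$ of cost $T(N)$ yields an algorithm of cost $CN^{P+1}(T(N)+N^P)$ whose output $\sigma\in\Sigma_N$ satisfies
\[
\pr\Bigl(H_N(\sigma;J)\ge\max_{\Sigma_N}H_N-\alpha N\Bigr)\longrightarrow1.
\]
\end{theorem}

These three theorems are unconditional. A lower bound against all polynomial-time algorithms needs a hardness assumption.

\begin{conjecture}[Lipschitz algorithms are optimal]\label{conj}
Fix a model, a profile $\pi$, numbers $0<\eta<\eta_0$, and an infinite set of sizes $N$. Suppose that, along this set, every Lipschitz algorithm finds an $\eta_0$-solution for $\pi$ with probability tending to zero. Then no polynomial-time algorithm finds an $\eta$-solution for $\pi$ with probability tending to one along this set.
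\end{conjecture}

For the point mass at $1$, this is a form of the usual conjecture that the Lipschitz threshold of~\cite{HS25} is also the threshold for polynomial time. In the spherical model a change of radius only changes the mixture, so the other profiles add nothing. For Ising spins with a general profile, the statement extends the usual conjecture.

\begin{corollary}[Computational threshold]\label{cor:threshold}
Assume Conjecture~\ref{conj}, and let $p_m\ge3$. For every $\beta>\bc$ there is $\eps>0$ for which no polynomial-time $\eps$-estimator at $\beta$ exists.
\end{corollary}

For Ising mixtures with $p_m\ge3$ and every $\beta<\bc$, inverse polynomial accuracy is attainable in polynomial time~\cite[Theorem~26]{SZ26}. The corollary therefore settles, subject to the conjecture, every inverse temperature other than $\bc$ itself.

\begin{remark}[Scope]
In cases \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:ground}, hardness at every $\beta>\bc$ follows from a much weaker assumption, namely that near ground states of the original model cannot be found efficiently. In case \textup{(i)} the Lipschitz threshold is strictly below the ground state energy~\cite{ABC13,HS23}. In case \textup{(ii)} an overlap gap appears above any fixed positive fraction of the ground state energy once $p$ is large~\cite{GJK23}.

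Theorem~\ref{thm:search} includes the Sherrington--Kirkpatrick model, but Theorem~\ref{thm:barrier} does not. We prove no hardness result for that model.
\end{remark}

\subsection{The algorithm}

Write $H_N(x;J)=\sqrt N\langle J,u(x)\rangle$, where $u(x)\in\R^d$ has coordinates
\[
u(x)_i=\gamma_pN^{-p/2}x_{i_1}\cdots x_{i_p}\qquad(i\in\mathcal I_p).
\]
Let $\mu_\beta$ be the Gibbs measure, with density proportional to $e^{\beta H_N}$ with respect to $\rho_N$. We denote the integral of $\varphi$ against a measure $\mu$ by $\mu(\varphi)$. The \emph{Gibbs mean} $M_\beta=\mu_\beta(u)$ satisfies $\nabla_JF_N=\beta\sqrt N M_\beta$.

Algorithm~\ref{alg:mean} estimates $M_\beta$. Here $\clip$ is the projection of $\R$ onto $[-1,1]$. Algorithm~\ref{alg:search} treats the estimate as a rank-one tensor and rounds it to $\Sigma_N(\pi)$. Its noise level $a\in(0,1)$ is a small constant, chosen in Section~\ref{sec:main}. All Gaussian vectors drawn by the algorithms are independent and standard.

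\begin{algorithm}[ht]
\caption{\textsc{GibbsMean}$(J)$}\label{alg:mean}
\begin{algorithmic}[1]
\Require Disorder $J$ and an $\eps$-estimator $\cA$ at $\beta$.
\State $s\gets\eps^{1/4}$, $b\gets(\beta^2-s^2/N)^{1/2}$ and $n\gets\lceil d/\eps\rceil$.
\For{$j=1,\ldots,n$}
\State Draw $G_j\in\R^d$ and set $J^\pm\gets(bJ\pm sG_j/\sqrt N)/\beta$.
\State $D_j\gets\clip(\cA(J^+)-\cA(J^-))$.
\EndFor
\State \Return $\widehat M=(2sn)^{-1}\sum_jD_jG_j$.
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[ht]
\caption{\textsc{Search}$(J,\pi)$, run for each $\pi\in\Pi$}\label{alg:search}
\begin{algorithmic}[1]
\For{$N$ independent trials}
\State Draw $G\in\R^d$ and set $J'\gets(1-a)J+\sqrt{2a-a^2}\,G$.
\State $\widehat M\gets\textsc{GibbsMean}(J')$.
\State Arrange the order-$P$ coordinates of $\widehat M$ as an $N\times N^{P-1}$ matrix $S$, with zeros at missing tuples.
\State Draw $g\in\R^{N^{P-1}}$ and record a maximizer of $\langle z,Sg\rangle$ over $z\in\Sigma_N(\pi)$.
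\EndFor
\State \Return the recorded point with the largest value of $H_N(\cdot\,;J)$.
\end{algorithmic}
\end{algorithm}

The maximization in line~5 is done by sorting in the Ising model and by rescaling in the spherical model.

\subsection{Ideas of the proof}

\step{From values to the gradient.} Resampling a fraction of order $1/N$ of the disorder keeps the instance typical. In the glass phase it changes $F_N$ by an amount of order one. By Bessel's inequality, a small error in the values causes only a small error in the averaged finite differences, whatever the dimension. Constant accuracy therefore suffices to estimate $M_\beta$ (Section~\ref{sec:mean}).

\step{Condensation.} The Gibbs mean is generally a superposition of several states. Observing $u(\sigma)$ through a Gaussian channel for a bounded time makes the posterior nearly a single state. This posterior is again a Gibbs measure of the same model, and the law of its disorder has a bounded $L^2$ density. Hence the original Gibbs measure is nearly a single state with probability bounded below. On that event $M_\beta$ is close to $u(z)$ for one vector $z$ (Section~\ref{sec:state}). No description of the replica symmetry breaking is needed.

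\step{Optimality and the barrier.} The free energy around $z$ is $\beta H_N(z)$ plus a term that is almost constant on the orbit of $z$. Since $z$ carries the full free energy, it almost maximizes $H_N$ on its orbit. The same identity shows that aligning with a fixed direction to extent $\sqrt r$ costs energy of order $rN$. Many solutions with pairwise overlap $r$ share such a direction. Choosing that direction according to the disorder gains only $O(\sqrt{\xi(r)}\,N)$, which is $O(r^{3/2}N)$ when $p_m\ge3$. So such families do not exist, although a successful Lipschitz algorithm would produce them (Section~\ref{sec:orbit}).

\step{Completing the proof.} One trial succeeds with probability bounded below. Reverse hypercontractivity shows that independent perturbations of a typical disorder raise this probability to $1-o(1)$ (Section~\ref{sec:main}).

\subsection{Related work}

Wu's paper~\cite{Wu26} was our starting point. It covers the second-moment regime with weak fields and general symmetric disorder, and it uses reverse hypercontractivity for a different purpose, to bound the lower tail of $Z_N$. Bencs et al.~\cite{BHL25} identify the replica-symmetric phase as the natural range in which to hope for efficient counting. Corollary~\ref{cor:threshold} supports this view. Lower bounds against stable algorithms are known for sampling~\cite{AMS22} and for optimization~\cite{HS25,HS23,GJK23}. They do not transfer to counting by a general argument, since counting remains easy in the shattered part of the high-temperature phase, where sampling is believed to be hard~\cite{BHL25,SZ26}.

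Several of our tools are borrowed. Gradient estimates from Gaussian differences are standard in derivative-free optimization~\cite{NS17}, and tensor unfolding is from~\cite{RM14}. Lemma~\ref{lem:local} is the stochastic localization form of the pinning lemma~\cite{Eld20,AM22}. For models satisfying the Ghirlanda--Guerra identities, condensation statements like Lemma~\ref{lem:condense} follow from Talagrand's construction of pure states~\cite{Tal10}. The uniform concentration of replicated free energies in Section~\ref{sec:orbit}, and its use to show that centers of states have maximal energy, are due to Subag~\cite{Sub24} and Chen, Panchenko and Subag~\cite{CPS23}. We reprove the version that we need. The barrier is a multiple overlap gap argument in the tradition of~\cite{GS17,RV17}, and uniform concentration was brought to such arguments in~\cite{HS23}. The moment computation in Section~\ref{sec:large} follows Talagrand~\cite{Tal00}.

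\section{The free energy and its gradient}\label{sec:mean}

From now on we often omit $N$ and $J$ from the notation. Constants may depend on the model and on $\beta$.

\subsection{Basic estimates}

The map $u$ satisfies
\begin{align}
\langle u(x),u(y)\rangle&=\xi(R(x,y))+O(1/N)&&(x,y\in\operatorname{conv}\Sigma_N),\label{eq:cov}\\
|u(x)|\le1,\qquad|u(x)-u(y)|&\le P\|x-y\|&&(\|x\|,\|y\|\le1).\label{eq:ulip}
\end{align}
The error in~\eqref{eq:cov} comes from the omitted tuples in the Ising model. The norm $|u(\sigma)|$ is constant on $\Sigma_N$. The group $\cG_N$ acts orthogonally on $\R^d$, with $u(gx)=gu(x)$. In particular, $\E\mu_\beta=\rho_N$.

Let $\Lambda(J)$ be the least number such that $|H(x)-H(y)|\le\Lambda N\|x-y\|$ whenever $\|x\|,\|y\|\le1$. Since $H(0)=0$, also $|H(x)|\le\Lambda N$. The usual net bound for the injective norm of a Gaussian tensor gives a constant $C_1$ with
\begin{equation}\label{eq:Lambda}
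\pr(\Lambda>C_1)\le e^{-N},\qquad\E\Lambda\le C_1.
\end{equation}
The free energy, and every maximum of $H$ plus a deterministic function over a subset of the ball, is an $O(\sqrt N)$-Lipschitz function of $J$. Each therefore differs from its mean by $o(N)$ in probability.

We use one deep input: \emph{the limit $f(\beta)$ exists and is a concave function of $\beta^2$.} For Ising spins, existence is the Parisi formula~\cite{Pan14}, and concavity is due to Auffinger and Chen~\cite[Theorem~1 and the paragraph after it]{AC16}. Omitting the tuples with repeated sites changes $\E F_N$ by only $O(1)$. For spherical spins, the Crisanti--Sommers formula~\cite{Tal06,Che13} expresses $f$ as an infimum of affine functions of $\beta^2$.

\begin{lemma}\label{lem:thermo}
The function $f$ is differentiable on $(0,\infty)$, and the following hold for $\beta>0$.
\begin{enumerate}[\upshape(i)]
\item If $\beta>\bc$, then $0<\beta^2/2-f(\beta)\le(\beta^2-\bc^2)Q(\beta)/2$.
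\item $\E|M_\beta|^2\to Q(\beta)$. If $\sigma$ is sampled from $\mu_\beta$, then $H(\sigma)/N\to f'(\beta)$ in probability.
\item If $b_N=\beta+O(1/N)$, then $\E\,d_{\mathrm{TV}}(\mu_{b_N},\mu_\beta)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Convexity in $\beta$ and concavity in $\beta^2$ give opposite inequalities between the two one-sided derivatives, so $f$ is differentiable. The function $\beta^2/2-f$ is nonnegative by Jensen's inequality and vanishes at $\bc$. As a function of $\beta^2$ it is convex, with derivative $Q/2$. This proves~(i).

Gaussian integration by parts gives $N^{-1}\partial_\beta\E F_N=\beta(|u(\sigma)|^2-\E|M_\beta|^2)$. Derivatives of convex functions converge where the limit is differentiable, which gives the first claim in~(ii). For $t,x>0$,
\[
\mu_\beta\bigl(H\ge N(f'(\beta)+x)\bigr)\le\exp\bigl\{F(\beta+t)-F(\beta)-tN(f'(\beta)+x)\bigr\}.
\]
For small $t$ the right side tends to zero in probability. The lower tail is treated in the same way.

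For~(iii), the density of $\mu_{b_N}$ with respect to $\mu_\beta$ is proportional to $\exp\{(b_N-\beta)(H-Nf'(\beta))\}$. The exponent is bounded when $\Lambda\le C_1$, and it tends to zero in probability by~(ii).
\end{proof}

\subsection{Estimating the Gibbs mean}

\begin{proposition}\label{prop:mean}
There is an absolute constant $C_0$ such that, for $\beta>0$ and $\eps\in(0,1)$, the output of Algorithm~\ref{alg:mean} satisfies
\[
\limsup_{N\to\infty}\E|\widehat M-M_\beta|^2\le C_0\sqrt\eps.
\]
\end{proposition}

\begin{proof}
Consider one iteration and omit the index $j$. In this proof $C$ denotes absolute constants. Both $J^+$ and $J^-$ are standard Gaussian, and
\[
\beta H(\sigma;J^\pm)=bH(\sigma;J)\pm s\langle G,u(\sigma)\rangle.
\]
Put $X=F(\beta;J^+)-F(\beta;J^-)$, $Y=2s\langle G,M_b\rangle$ and $\phi(\sigma)=\langle G,u(\sigma)-M_b\rangle$. Then
\[
X-Y=\log\mu_b(e^{s\phi})-\log\mu_b(e^{-s\phi}).
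\]
Since $\mu_b(\phi)=0$, each logarithm lies between $0$ and $\frac12s^2\mu_b(\phi^2e^{s|\phi|})$. Given $J$ and $\sigma$, the variable $\phi(\sigma)$ is centered Gaussian with variance at most $4$. Hence $\E(X-Y)^2\le Cs^4$.

The guarantee on $\cA$ gives $\E(D-\clip X)^2\le4\eps^2+8\eps\le12s^4$. Also $\E(Y-\clip Y)^2\le\E Y^4\le Cs^4$. Since $\clip$ is $1$-Lipschitz, we conclude that $\E(D-Y)^2\le Cs^4$.

Given $J$, the coordinates of $G$ are orthonormal and $\E[YG\mid J]=2sM_b$. Bessel's inequality yields
\[
\E\Bigl|\frac{\E[DG\mid J]}{2s}-M_b\Bigr|^2\le\frac{\E(D-Y)^2}{4s^2}\le Cs^2.
\]
Averaging $n$ conditionally independent copies adds at most $d/(4s^2n)\le s^2/4$ to the mean-square error. Finally, $\E|M_b-M_\beta|^2\to0$ by Lemma~\ref{lem:thermo}(iii).
\end{proof}

\section{Condensation on a single state}\label{sec:state}

In Sections~\ref{sec:state} and~\ref{sec:orbit} we fix $\beta>\bc$ and write $\mu=\mu_\beta$, $M=M_\beta$ and $Q=Q(\beta)>0$. We first show that the covariance of $u$ under $\mu$ is small with probability bounded below. We then find the center of the corresponding state.

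\subsection{Localization}

Let $\nu$ be a probability measure, and let $\varphi$ be a measurable map into the unit ball of a Euclidean space. Sample $\sigma$ from $\nu$ and observe $Y_t=t\varphi(\sigma)+B_t$, where $B$ is an independent Brownian motion. The posterior law of $\sigma$ is
\[
\nu_t(d\sigma)=\frac{e^{\langle Y_t,\varphi(\sigma)\rangle-t|\varphi(\sigma)|^2/2}}{L_t(Y_t)}\,\nu(d\sigma),\qquad L_t(y)=\nu\bigl(e^{\langle y,\varphi\rangle-t|\varphi|^2/2}\bigr).
\]

\begin{lemma}\label{lem:local}
For every $t\ge0$, the following hold.
\begin{enumerate}[\upshape(i)]
\item $|\nu(\varphi)|^2+\int_0^t\E|\Cov_{\nu_s}\varphi|^2\,ds=\E|\nu_t(\varphi)|^2\le1$.
\item The law of $Y_t$ has density $L_t$ with respect to the law of $B_t$, and $\E L_t(B_t)^2\le e^t$.
\item $\E\,\nu\bigl((d\nu_t/d\nu)^2\bigr)\le e^{4t}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The posterior mean satisfies $d\nu_t(\varphi)=(\Cov_{\nu_t}\varphi)\,dW_t$ for a Brownian motion $W$; see~\cite{Eld20,AM22}. It\^o's isometry gives~(i). For~(ii), Gaussian integration gives $\E L_t(B_t)^2=\nu^{\otimes2}(e^{t\langle\varphi(\sigma),\varphi(\tau)\rangle})$.

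The left side of~(iii) is the mean of $d\nu_t/d\nu$ evaluated at the sampled $\sigma$. By Jensen's inequality, $1/L_t(y)\le\nu(e^{-\langle y,\varphi\rangle+t|\varphi|^2/2})$. Integrating over $B_t$ then bounds this mean by $\nu^{\otimes2}(e^{t|\varphi(\sigma)-\varphi(\tau)|^2})\le e^{4t}$.
\end{proof}

\begin{lemma}[Condensation]\label{lem:condense}
For every $\theta\in(0,Q)$,
\[
\liminf_{N\to\infty}\pr\bigl(|\Cov_\mu u|\le\theta,\ |M|^2\ge Q-\theta\bigr)>0.
\]
\end{lemma}

\begin{proof}
Given $J$, apply Lemma~\ref{lem:local} with $\nu=\mu$ and $\varphi=u$, and average over $J$. Put $t_0=32\theta^{-3}$. There is a deterministic $t=t_N\in[0,t_0]$ with $\E|\Cov_{\nu_t}u|^2\le1/t_0$. Moreover $\E|\nu_t(u)|^2\ge Q-o(1)$ by Lemma~\ref{lem:thermo}(ii). Since $|\nu_t(u)|\le1$, it follows that
\[
\pr\bigl(|\nu_t(u)|^2\ge Q-\theta/2\bigr)\ge\theta/2-o(1),\qquad\pr\bigl(|\Cov_{\nu_t}u|>\theta/2\bigr)\le\theta/8.
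\]
Thus the event $\mathcal E=\{|\Cov_{\nu_t}u|\le\theta/2,\ |\nu_t(u)|^2\ge Q-\theta/2\}$ has probability at least $\theta/4$ for large $N$. It is determined by $(J,Y_t)$.

Now replace $Y_t$ by a centered Gaussian vector of covariance $tI$ that is independent of $J$. By Lemma~\ref{lem:local}(ii) and the Cauchy--Schwarz inequality, $\mathcal E$ has probability at least $e^{-t_0}\theta^2/16$ under this product law.

Because $|u|$ is constant on $\Sigma_N$, the measure $\nu_t$ has density proportional to $\exp\{\beta H(\sigma;J)+\langle Y_t,u(\sigma)\rangle\}$ with respect to $\rho_N$. It is therefore the Gibbs measure with inverse temperature and disorder
\[
b_N=(\beta^2+t/N)^{1/2},\qquad(\beta J+Y_t/\sqrt N)/b_N.
\]
Under the product law this disorder is standard Gaussian. Lemma~\ref{lem:thermo}(iii) lets us replace $b_N$ by $\beta$, changing the mean and covariance of $u$ by $o(1)$ in probability.
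\end{proof}

\subsection{The center of the state}

Fix $0<\delta<\min\{1/2,Q/6\}$, and put
\[
\zeta=\frac{\delta}{8P},\qquad k=\lceil16/\delta^2\rceil.
\]
Choose a finite set $\Pi$ of profiles such that, for large $N$, each point of $\operatorname{conv}\Sigma_N$ is within $\|\cdot\|$-distance $\zeta$ of $\Sigma_N(\pi)$ for some $\pi\in\Pi$. In the spherical model, point masses suffice. In the Ising model, this distance is the quadratic Wasserstein distance between the empirical laws of the absolute coordinates. So $\Pi$ exists by compactness of the set of probability measures on $[0,1]$.

For each $\pi\in\Pi$, fix a $\zeta$-net $\cN_\pi\subseteq\Sigma_N(\pi)$ with at most $(3/\zeta)^N$ points. For $\sigma^1,\ldots,\sigma^k\in\Sigma_N$, write $\bar\sigma=k^{-1}\sum_j\sigma^j$ and $\bar u=k^{-1}\sum_ju(\sigma^j)$. Define
\[
\mathcal B(z)=\bigl\{(\sigma^1,\ldots,\sigma^k):\|\bar\sigma-z\|\le\delta,\ |\bar u-u(z)|\le\delta\bigr\}.
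\]

\begin{proposition}\label{prop:state}
There is $c>0$ such that, for every large $N$, some $\pi=\pi_N\in\Pi$ has the following properties. First, $\xi(q_\pi)\ge Q-3\delta$. Second, with probability at least $c$, there is $z\in\cN_\pi$ such that
\begin{equation}\label{eq:state}
|M-u(z)|\le\delta,\qquad\mu^{\otimes k}(\mathcal B(z))\ge c,\qquad\mu^{\otimes2}\bigl(|R(\sigma^1,\sigma^2)-q_\pi|\le\delta\bigr)\ge c.
\end{equation}
\end{proposition}

\begin{proof}
Set
\[
\lambda=\frac{\delta^4}{(128P)^2},\qquad t_1=\frac3{\lambda^2},\qquad K=3e^{4t_1},\qquad\theta=\frac{\delta^2}{16K}.
\]
Fix a disorder in the event of Lemma~\ref{lem:condense}. Apply Lemma~\ref{lem:local} to $\mu$ once more, now with $\varphi(\sigma)=\sigma/\sqrt N$. At some time in $[0,t_1]$ the expected squared norm of the posterior covariance is at most $1/t_1$. By Markov's inequality, some realization $\nu$ of the posterior at that time satisfies
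\[
|\Cov_\nu(\sigma/\sqrt N)|\le\lambda,\qquad\mu\bigl((d\nu/d\mu)^2\bigr)\le K.
\]
Let $m=\nu(\sigma)$. Under $\nu^{\otimes2}$, the overlaps $R(\sigma^1,m)$ and $R(\sigma^1,\sigma^2)$ both have mean $\|m\|^2$. Their variances are at most $\lambda$ and $\lambda^2+2\lambda\le3\lambda$, respectively. The function $\xi$ is $P$-Lipschitz on $[-1,1]$, so~\eqref{eq:cov} gives
\begin{align*}
|\nu(u)-u(m)|^2&=\nu^{\otimes2}\bigl(\xi(R(\sigma^1,\sigma^2))\bigr)-2\nu\bigl(\xi(R(\sigma,m))\bigr)+\xi(\|m\|^2)+O(1/N)\\
&\le4P\sqrt\lambda+O(1/N)\le(\delta/4)^2.
\end{align*}
For every unit vector $w\in\R^d$, the Cauchy--Schwarz inequality gives
\[
|\langle w,\nu(u)-M\rangle|\le\sqrt{K\,|\Cov_\mu u|}\le\sqrt{K\theta}=\delta/4.
\]

Choose $\pi\in\Pi$ and $z\in\cN_\pi$ with $\|z-m\|\le2\zeta$. By~\eqref{eq:ulip}, $|u(z)-u(m)|\le\delta/4$. Hence $|\nu(u)-u(z)|\le\delta/2$ and $|M-u(z)|\le\delta$. The latter bound also gives
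\[
\xi(q_\pi)=|u(z)|^2+o(1)\ge Q-\theta-2\delta-o(1)\ge Q-3\delta.
\]

Under $\nu^{\otimes k}$, both $\|\bar\sigma-m\|^2$ and $|\bar u-\nu(u)|^2$ have mean at most $1/k$. Therefore $\nu^{\otimes k}(\mathcal B(z))\ge1-8/(k\delta^2)\ge1/2$. Next, $|\|m\|^2-q_\pi|\le\delta/2$ for large $N$, so Chebyshev's inequality gives $\nu^{\otimes2}(|R(\sigma^1,\sigma^2)-q_\pi|\le\delta)\ge1/2$. By the Cauchy--Schwarz inequality, the corresponding $\mu$-probabilities are at least $1/(4K^k)$ and $1/(4K^2)$.

Thus, on an event of probability bounded below, \eqref{eq:state} holds for some $\pi\in\Pi$ with $\xi(q_\pi)\ge Q-3\delta$. Since $\Pi$ is finite, one profile accounts for at least a fraction $1/|\Pi|$ of this probability.
\end{proof}

\section{Ground states with a prescribed profile}\label{sec:orbit}

Keep the notation of Proposition~\ref{prop:state}, and write $\pi=\pi_N$ and $H^*=H_N^*(\pi)$. We show that the center $z$ is a near ground state of $\Sigma_N(\pi)$. The same argument bounds the response of the ground state energy to an external field, and this bound leads to the overlap gap.

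\subsection{Optimality and response to a field}

\begin{proposition}\label{prop:response}
There is a constant $C$, independent of $\delta$, such that the following hold with $\omega=C\delta\sqrt{\log(1/\delta)}$.
\begin{enumerate}[\upshape(i)]
\item With probability tending to one, every $z\in\cN_\pi$ with $\mu^{\otimes k}(\mathcal B(z))\ge c$ satisfies $H(z)\ge H^*-\omega N$.
\item For large $N$, every deterministic $v$ with $\|v\|=1$ and every $h\in[0,1]$ satisfy
\begin{equation}\label{eq:response}
\E\max_{z\in\Sigma_N(\pi)}\bigl[H(z)+hNR(z,v)\bigr]\le\E H^*+\Bigl(\frac{\beta h^2}2+\omega\Bigr)N.
\end{equation}
\end{enumerate}
\end{proposition}

\begin{proof}
For $z\in\Sigma_N(\pi)$, define
\[
W(z)=\frac1k\log\int_{\mathcal B(z)}\exp\bigl\{k\beta\sqrt N\langle J,\bar u-u(z)\rangle\bigr\}\,d\rho_N^{\otimes k}.
\]
By $\cG_N$-invariance, neither $\rho_N^{\otimes k}(\mathcal B(z))$ nor $V=\E W(z)$ depends on $z$. The former is positive by Proposition~\ref{prop:state}. The definition gives
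\begin{equation}\label{eq:band}
\beta H(z)+W(z)-F=\frac1k\log\mu^{\otimes k}(\mathcal B(z))\le0.
\end{equation}
Since $|\bar u-u(z)|\le\delta$ on $\mathcal B(z)$, the function $J\mapsto W(z)$ is $\beta\delta\sqrt N$-Lipschitz. Put
\[
\Delta=\max_{z\in\cN_\pi}|W(z)-V|,\qquad\kappa=\beta\delta\sqrt{2\log(3/\zeta)+2}.
\]
Gaussian concentration and the bound on $|\cN_\pi|$ give $\pr(\Delta>\kappa N)\le2e^{-N}$ and $\E\Delta\le\kappa N$.

Suppose that $\Delta\le\kappa N$ and $\mu^{\otimes k}(\mathcal B(z))\ge c$. Applying~\eqref{eq:band} to $z$ and to any $z'\in\cN_\pi$, we obtain
\begin{equation}\label{eq:compare}
\beta H(z')+V-\kappa N\le F\le\beta H(z)+V+\kappa N+O(1).
\end{equation}
Some $z'\in\cN_\pi$ has $H(z')\ge H^*-\Lambda\zeta N$. Together with~\eqref{eq:Lambda}, this proves~(i).

For large $N$, the second inequality in~\eqref{eq:compare} holds for some $z$ with probability at least $c/2$. Since $F$ and $H^*$ concentrate,
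\begin{equation}\label{eq:equilibrium}
\E F\le\beta\,\E H^*+V+\kappa N+o(N).
\end{equation}
Let $F^h=\log\int\exp\{\beta H(\sigma)+\beta h\langle\sigma,v\rangle\}\,d\rho_N$. Jensen's inequality and $\E\mu=\rho_N$ give
\[
\E F^h-\E F\le\log\int e^{\beta h\langle\sigma,v\rangle}\,d\rho_N\le\beta^2h^2N/2.
\]
The last step holds because $\rho_N$ is subgaussian with variance proxy one in both models. For a lower bound on $F^h$, write $e^{kF^h}$ as an integral over $k$ replicas and restrict it to $\mathcal B(z)$. On that set $R(\bar\sigma,v)\ge R(z,v)-\delta$, so
\[
F^h\ge\beta\max_{z\in\cN_\pi}\bigl[H(z)+hNR(z,v)\bigr]+V-\Delta-\beta\delta N.
\]
Take expectations and use~\eqref{eq:equilibrium}. Passing from $\cN_\pi$ to $\Sigma_N(\pi)$ costs at most $(C_1+1)\zeta N$ in expectation. This proves~(ii).
\end{proof}

\subsection{The overlap gap}

Assume now that $p_m\ge3$, and set
\begin{equation}\label{eq:constants}
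r=\min\Bigl\{\frac Q4,\ \beta^2,\ \frac1{(360\beta)^2}\Bigr\},\qquad\eta_0=\min\Bigl\{\frac r8,\ \frac r{72\beta}\Bigr\},\qquad n=\lceil r^{-3}\rceil.
\end{equation}
These constants do not depend on $\delta$. Take $\delta$ so small that $\omega\le\eta_0$. Note that $q_\pi\ge\xi(q_\pi)\ge Q/2\ge2r$. With $h=\sqrt r/(3\beta)$, the bound~\eqref{eq:response} gives
\begin{equation}\label{eq:cost}
\E\max_{z\in\Sigma_N(\pi)}\Bigl[H(z)+hN\Bigl(R(z,v)-\frac{\sqrt r}3\Bigr)\Bigr]\le\E H^*-\frac{rN}{18\beta}+\omega N\le\E H^*-\frac{rN}{24\beta}.
\end{equation}

For $t\in[0,1]$, let $J^i=\sqrt t\,G^0+\sqrt{1-t}\,G^i$ for $1\le i\le n$, where $G^0,\ldots,G^n$ are independent standard Gaussian vectors.

\begin{lemma}\label{lem:gap}
For large $N$ and any fixed $t\in[0,1]$, the following holds with probability at least $1-e^{-N/2}$. Every family $z^1,\ldots,z^n\in\Sigma_N(\pi)$ with $|R(z^i,z^j)-r|\le r/2$ for all $i\ne j$ satisfies
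\[
\frac1n\sum_{i=1}^nH(z^i;J^i)\le\E H^*-2\eta_0N.
\]
\end{lemma}

\begin{proof}
The average $\bar z$ of such a family has $\|\bar z\|^2\ge r/2$. Fix a $\frac12$-net of $\{v:\|v\|=1\}$ with at most $5^N$ points. Some point $v$ of this net has $R(\bar z,v)\ge\|\bar z\|/2\ge\sqrt r/3$.

For each $v$ in the net, let $X_v$ be the maximum of $n^{-1}\sum_iH(z^i;J^i)$ over the families in the statement with $R(\bar z,v)\ge\sqrt r/3$. We ignore $v$ if there is no such family. Applying~\eqref{eq:cost} to each $J^i$ gives
\[
\E X_v\le\E H^*-\frac{rN}{24\beta}.
\]
By~\eqref{eq:cov} and $p_m\ge3$, each Gaussian variable in this maximum has variance at most
\[
N\bigl(1/n+\xi(3r/2)\bigr)+O(1)\le5r^3N.
\]
Gaussian concentration gives $\pr(X_v>\E X_v+5r^{3/2}N)\le e^{-5N/2}$, and $5^Ne^{-5N/2}\le e^{-N/2}$. Finally, \eqref{eq:constants} gives $5r^{3/2}\le r/(72\beta)$ and
\[
\frac r{24\beta}-\frac r{72\beta}=\frac r{36\beta}\ge2\eta_0.\qedhere
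\]
\end{proof}

\begin{proposition}\label{prop:barrier}
If $p_m\ge3$ and $\omega\le\eta_0$, then every Lipschitz algorithm returns an $\eta_0$-solution for $\pi_N$ with probability tending to zero.
\end{proposition}

\begin{proof}
Suppose that a Lipschitz algorithm $A$ succeeds with probability at least $c'>0$ along a subsequence. By fixing its seed, we may assume that $A$ is deterministic. Let
\[
\chi(t)=\E R(A(J^1),A(J^2)).
\]
This function is continuous, with $\chi(0)=\|\E A\|^2$ and $\chi(1)=\E\|A\|^2$. Each overlap $R(A(J^i),A(J^j))$ is a $2L/\sqrt N$-Lipschitz function of $G^0,\ldots,G^n$. It is therefore within $o(1)$ of its mean in probability. In particular, success implies $\chi(1)\ge q_\pi-2\eta_0-o(1)>r$. After passing to a further subsequence, one of two cases holds throughout.

Suppose first that $\chi(0)\le r$, and choose $t$ with $\chi(t)=r$. The inputs $J^i$ are independent and identically distributed given $G^0$. By Jensen's inequality, $A$ succeeds on all $n$ of them with probability at least $(c')^n$. Let $z^i\in\Sigma_N(\pi)$ witness the success on $J^i$. With probability at least $(c')^n-o(1)$,
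\[
|R(z^i,z^j)-r|\le2\eta_0+o(1)\le r/2\quad(i\ne j),\qquad H(z^i;J^i)\ge\E H^*-\eta_0N-o(N).
\]
This contradicts Lemma~\ref{lem:gap}.

Suppose next that $\chi(0)>r$, and put $v=\E A/\|\E A\|$. By concentration, $R(A(J),v)\ge\sqrt r-o(1)$ with high probability. With probability at least $c'-o(1)$, a witness $z$ then has
\[
R(z,v)\ge\sqrt r/3,\qquad H(z)\ge\E H^*-\eta_0N-o(N).
\]
The maximum in~\eqref{eq:cost} concentrates and $\eta_0<r/(24\beta)$, so this is again a contradiction.
\end{proof}

\section{Ising states near the corners of the cube}\label{sec:large}

This section concerns the Ising model. We show that for large $p$ the profile is close to the point mass at $1$, however close $\beta$ is to $\bc$. We then round such profiles to $\Sigma_N$. The bound $\E\max_{\Sigma_N}H\le N\sqrt{2\log2}$ gives
\begin{equation}\label{eq:Qlower}
f'(\beta)\le\sqrt{2\log2},\qquad Q(\beta)\ge1-\sqrt{2\log2}/\beta.
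\end{equation}

\subsection{Overlaps for large $p$}

\begin{proposition}\label{prop:large}
For every $\alpha\in(0,1/2)$ there is $p_0$ such that, in the pure Ising model with $p\ge p_0$ and for every $\beta>\bc$,
\[
\E\,\mu_\beta^{\otimes2}\bigl(Q(\beta)/2\le|R(\sigma^1,\sigma^2)|^p\le1-\alpha\bigr)\longrightarrow0.
\]
\end{proposition}

\begin{proof}
For $x\in[-1,1]$, let
\[
I(x)=\frac{1+x}2\log(1+x)+\frac{1-x}2\log(1-x),\qquad\psi_p(x)=I(x)-2\log2\,\frac{|x|^p}{1+|x|^p}.
\]
At most $4^Ne^{-NI(x)}$ pairs have overlap $x$. For such a pair, $H(\sigma)+H(\tau)$ has variance at most $2N(1+|x|^p)+O(1)$. Hence, for $y>0$,
\begin{equation}\label{eq:pairs}
\E\,\#\{(\sigma,\tau):R(\sigma,\tau)=x,\ H(\sigma),H(\tau)\ge yN\}\le4^N\exp\Bigl\{-NI(x)-\frac{Ny^2}{1+|x|^p}+O(1)\Bigr\}.
\end{equation}

\step{Step 1: a bound on $\psi_p$.} If $|x|^{p-2}\le1/8$, then $I(x)\ge x^2/2$ gives $\psi_p(x)\ge x^2/4$. Otherwise $|x|\ge8^{-1/(p-2)}$, so $I(x)\ge\log2-o_p(1)$ and
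\[
\psi_p(x)\ge\log2\,\frac{1-|x|^p}{1+|x|^p}-o_p(1).
\]
Thus $\psi_p\ge-o_p(1)$ uniformly, and for each $\alpha\in(0,1/2)$ and all large $p$,
\begin{equation}\label{eq:psi}
\psi_p(x)\ge\alpha x^2/4\qquad\text{whenever }|x|^p\le1-\alpha.
\end{equation}

\step{Step 2: $\bc^2\to2\log2$ as $p\to\infty$.} Fix $y>0$ with $y^2<2\log2$. Step~1 shows that, for large $p$, we have $I(x)\ge y^2|x|^p/(1+|x|^p)$ for all $x$. Let $X$ count the configurations with $H(\sigma)\ge yN$. Then $\E X=2^Ne^{-Ny^2/2+o(N)}$, and~\eqref{eq:pairs} gives $\E X^2\le e^{o(N)}(\E X)^2$. By the Paley--Zygmund inequality, $F(y)\ge Ny^2/2-o(N)$ with probability at least $e^{-o(N)}$. Gaussian concentration gives $f(y)\ge y^2/2$, so $\bc\ge y$. The bound $\bc^2\le2\log2$ follows from~\eqref{eq:Qlower}.

\step{Step 3: the first-moment loss.} For $\beta>\bc$, put $\en=f'(\beta)$ and $\ell=\beta\en-f(\beta)-\en^2/2$. By Lemma~\ref{lem:thermo}(i),
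\[
\ell=\frac{\beta^2}2-f(\beta)-\frac{(\beta-\en)^2}2\le\frac{\beta^2-\bc^2}2\,Q(\beta).
\]
Since $F\ge\beta\max_{\Sigma_N}H-N\log2$, we have $\beta\en-f(\beta)\le\log2$. Convexity gives $\en\ge f'(\bc)=\bc$. Hence also $\ell\le\log2-\bc^2/2=o_p(1)$.

Fix $y>0$. If $\beta^2\le2\log2+y$, the first bound gives $\ell/Q(\beta)\le y/2+o_p(1)$. Otherwise~\eqref{eq:Qlower} bounds $Q(\beta)$ below in terms of $y$, and the second bound gives $\ell/Q(\beta)\le o_p(1)$. As $y$ is arbitrary, for large $p$ we have
\begin{equation}\label{eq:loss}
2\ell\le\alpha Q(\beta)/16\qquad\text{for every }\beta>\bc.
\end{equation}

\step{Step 4: two Gibbs samples.} Fix such $p$ and $\beta$, and let $y>0$ be small. By Lemma~\ref{lem:thermo}(ii), at a cost of $o(1)$ we may assume that $|F/N-f(\beta)|\le y$ and that both samples satisfy $|H/N-\en|\le y$. Each such configuration has Gibbs weight at most $2^{-N}\exp\{N(\beta\en-f(\beta)+(\beta+1)y)\}$. By~\eqref{eq:pairs}, and since $\en^2\le2\log2$, the expected weight of these pairs at overlap $x$ is at most
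\[
\exp\bigl\{N(2\ell-\psi_p(x)+Cy)+O(1)\bigr\}.
\]
If $Q(\beta)/2\le|x|^p\le1-\alpha$, then $\psi_p(x)\ge\alpha Q(\beta)/8$ by~\eqref{eq:psi}. In view of~\eqref{eq:loss}, the bound is exponentially small when $y$ is small. Summing over the at most $N+1$ values of $x$ completes the proof.
\end{proof}

\subsection{Rounding}

The constant in the next lemma does not depend on the mixture.

\begin{lemma}\label{lem:round}
Let $\alpha\in(0,1/2)$. With probability tending to one,
\[
|H(z)-H(\sigma)|\le5\sqrt\alpha\,N
\]
for all $z\in[-1,1]^N$ with $\xi(\|z\|^2)\ge1-\alpha$ and all $\sigma\in\Sigma_N$ with $\sigma_iz_i=|z_i|$ for every $i$.
\end{lemma}

\begin{proof}
If $\sigma,\tau\in\Sigma_N$ and $\xi(R(\sigma,\tau))\ge1-2\alpha$, then $H(\sigma)-H(\tau)$ has variance at most $4\alpha N+O(1)$. By a union bound over $4^N$ pairs, with high probability all these differences are at most $4\sqrt\alpha\,N$ in absolute value. Assume this, and assume $\Lambda\le C_1$.

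Given $z$ and $\sigma$, let $\tau$ have independent $\pm1$ coordinates with mean $z$. Since $H$ is multilinear, $H(z)=\E_\tau H(\tau)$. Also $\E_\tau R(\tau,\sigma)=N^{-1}\sum_i|z_i|\ge\|z\|^2$. By Hoeffding's inequality, $\xi(R(\tau,\sigma))\ge1-2\alpha$ with probability $1-o(1)$, uniformly in $z$. The complementary event contributes $o(N)$, because $|H|\le C_1N$.
\end{proof}

\section{Proof of the main results}\label{sec:main}

\subsection{Amplification}

Let $U_t\phi(J)=\E_G\,\phi(tJ+\sqrt{1-t^2}\,G)$, where $G$ is standard Gaussian. Borell's reverse hypercontractive inequality~\cite{Bor82} states that, for $\phi\ge0$ and $s_1<s_2<1$,
\[
\|U_t\phi\|_{L^{s_1}}\ge\|\phi\|_{L^{s_2}}\qquad\text{whenever }t^2\le\frac{1-s_2}{1-s_1}.
\]

\begin{lemma}\label{lem:amplify}
Let $a\in(0,1)$, $0\le\phi\le1$ and $\E\phi\ge c>0$. For every $y>1$,
\[
\pr\bigl(U_{1-a}\phi<(c/y)^{1/a}\bigr)\le1/y.
\]
\end{lemma}

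\begin{proof}
Take $t=1-a$, $s_2=a$ and $s_1=-a/t$. Since $\E\phi^a\ge c$, Borell's inequality gives $\E(U_t\phi)^{-a/t}\le c^{-1/t}$. By Markov's inequality, the probability in question is at most $y^{-1/t}\le1/y$.
\end{proof}

\subsection{Proof of the theorems}

\begin{proof}[Proof of Theorem~\ref{thm:search}]
The argument works for every sufficiently small $\delta$. Take $\delta\le\eta/3$, and let $\Pi$, $\pi=\pi_N$ and $c$ be as in Proposition~\ref{prop:state}. Choose $\eps$ so that $8C_0\sqrt\eps\le c\delta^2$.

We first analyze one trial, whose disorder $J'$ is standard Gaussian. Until the last part of the proof, $H$, $H^*$, $M$ and $\Lambda$ refer to $J'$. By Proposition~\ref{prop:mean}, $\pr(|\widehat M-M|>\delta)\le c/4$ for large $N$. Combine this with Propositions~\ref{prop:state} and~\ref{prop:response}(i) and with~\eqref{eq:Lambda}. With probability at least $c/2$, we have $\Lambda\le C_1$, and some $z\in\Sigma_N(\pi)$ satisfies
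\[
|\widehat M-u(z)|\le2\delta,\qquad H(z)\ge H^*-\omega N.
\]
On this event, the matrix $S$ in Algorithm~\ref{alg:search} has the form
\[
S=\frac z{\sqrt N}\,w^{\mathsf T}+S',\qquad w=\gamma_P\Bigl(\frac z{\sqrt N}\Bigr)^{\otimes(P-1)},\qquad|S'|\le3\delta.
\]
Here the tuples omitted in the Ising model contribute $O(N^{-1/2})$ to $|S'|$. Also $|w|\ge\gamma_P(Q/3)^{(P-1)/2}$.

Over the choice of $g$, the event $\langle w,g\rangle\ge|w|/2$ has probability greater than $0.3$. The event $|S'g|>4|S'|$ has probability at most $1/16$. So with probability at least $1/5$, the vector $y=\sqrt N\,Sg/\langle w,g\rangle$ is a positive multiple of $Sg$ and satisfies $\|y-z\|\le24\delta/|w|$. All points of $\Sigma_N(\pi)$ have the same norm, so the recorded point $z'$ is a point of $\Sigma_N(\pi)$ nearest to $y$. Therefore $\|z'-z\|\le48\delta/|w|$. For small $\delta$ this gives
\begin{equation}\label{eq:trial}
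H(z')\ge H^*-\bigl(\omega+48C_1\delta/|w|\bigr)N\ge H^*-\eta N/2.
\end{equation}

Let $\phi(J')$ be the conditional probability, given $J'$, that the recorded point satisfies $H(z')\ge H^*-\eta N/2$. We have shown that $\E\phi\ge c/10$. Choose $a\in(0,1)$ with $2C_1\sqrt{2a}\le\eta/2$. Given $J$, the trials are independent and each succeeds with probability $U_{1-a}\phi(J)$. By Lemma~\ref{lem:amplify}, this is at least $(c/(10\log N))^{1/a}$ outside an event of probability $1/\log N$. Hence at least one of the $N$ trials succeeds with probability tending to one.

In each trial, $J'-J$ is centered Gaussian with covariance $2aI$. By~\eqref{eq:Lambda}, with probability at least $1-Ne^{-N}$, every trial satisfies
\[
\sup_{\|x\|\le1}|H(x;J')-H(x;J)|\le C_1\sqrt{2a}\,N\le\eta N/4.
\]
A successful trial then records a point whose energy under $J$ is within $\eta N$ of the maximum over $\Sigma_N(\pi)$. The returned point is at least as good.

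For each profile, the algorithm makes $2N\lceil d/\eps\rceil$ calls to $\cA$, with $O(N^P)$ further operations per call. Since $d=O(N^P)$, the cost is as stated.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
Take $\eta_0$ from~\eqref{eq:constants}. In the preceding proof, decrease $\delta$ until $\omega\le\eta_0$, and apply Proposition~\ref{prop:barrier}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:threshold}]
Apply Theorems~\ref{thm:search} and~\ref{thm:barrier} with $\eta=\eta_0/2$. Since $\Pi$ is finite, $\pi_N$ equals a fixed profile $\pi$ for infinitely many $N$. Along these sizes, a polynomial-time $\eps$-estimator would give a polynomial-time algorithm that finds $\eta$-solutions for $\pi$, while every Lipschitz algorithm fails to find $\eta_0$-solutions. This contradicts Conjecture~\ref{conj}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ground}]
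We may assume $\alpha<1$. In every case we run Algorithm~\ref{alg:search} with a small $\eta$, map each output $z_\pi$ to $\Sigma_N$, and return the resulting configuration of largest energy.

In case~(i), map $z\ne0$ to $z/\|z\|$. The Hamiltonian is homogeneous of degree $p$, and $\|z_{\pi_N}\|^{2p}\ge Q/4$ for large $N$. The energy deficit after rescaling is therefore at most $2\eta N/\sqrt Q$. This is at most $\alpha N$ when $\eta$ is small.

In cases~(ii) and~(iii), map $z$ to its sign vector. Put $\alpha'=(\alpha/20)^2$. We claim that we can arrange
\begin{equation}\label{eq:corner}
\xi(q_{\pi_N})\ge1-\alpha'/2\qquad\text{for large }N.
\end{equation}
In case~(iii), take $\beta_1=4\sqrt{2\log2}/\alpha'$ and $\eta\le\alpha'/4$. Then $\beta>\bc$, and~\eqref{eq:corner} follows from~\eqref{eq:Qlower} and Theorem~\ref{thm:search}.

In case~(ii), take $p_0$ from Proposition~\ref{prop:large} with parameter $\alpha'/4$. Choose $\delta$ so small that $(p+3)\delta\le Q/2$ and $p\delta\le\alpha'/4$. By Proposition~\ref{prop:state}, the overlap $R$ of two Gibbs samples is within $\delta$ of $q_{\pi_N}$ with probability at least $c^2$. Every such overlap satisfies $|R|^p\ge Q-(p+3)\delta\ge Q/2$. By Proposition~\ref{prop:large}, for large $N$ some such overlap has $|R|^p>1-\alpha'/4$. Hence $q_{\pi_N}^p\ge1-\alpha'/4-p\delta$, which proves~\eqref{eq:corner}.

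Now apply Lemma~\ref{lem:round} with parameter $\alpha'$. Every $\sigma\in\Sigma_N$ has a point $z\in\Sigma_N(\pi_N)$ with $\sigma_iz_i=|z_i|$ for all $i$. So, with probability tending to one,
\[
H(\operatorname{sign}z_{\pi_N})\ge H_N^*(\pi_N)-(\eta+5\sqrt{\alpha'})N\ge\max_{\Sigma_N}H-(\eta+10\sqrt{\alpha'})N.
\]
Since $10\sqrt{\alpha'}=\alpha/2$, taking $\eta\le\alpha/2$ completes the proof.
\end{proof}

\end{document}
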